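\documentclass[10pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ve}{\varepsilon}
\newcommand{\ovl}{\overline}
\newcommand{\wt}{\mathsf w}
\DeclareMathOperator{\GL}{GL}
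\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}

\title{A rank-zero converse theorem for Rankin--Selberg motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a central zero of a Rankin--Selberg $L$-function for $\GL_{n_1}\times\GL_{n_2}$ over a totally real or CM field forces the Bloch--Kato Selmer group to be nonzero. The ranks and the root number are arbitrary. The two representations are assumed to be polarizable and ordinary, with irreducible Galois representations whose Hodge--Tate weights are disjoint. The Selmer class comes from a congruence that we detect at a corner of the Borel--Serre boundary of a Siegel or unitary Shimura variety.
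\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real or CM field. We show that if the Rankin--Selberg $L$-function of two cuspidal representations of general linear groups over $F$ vanishes at its center, then the associated tensor product of Galois representations has a nonzero Bloch--Kato Selmer group (see Theorem~\ref{A}). The main hypotheses are ordinarity and the existence of a second critical point.

For a geometric $p$-adic representation $V$ of $\Gal_F$ of weight $-1$, the conjecture of Bloch and Kato \cite{BK} predicts that
\[
L(V,0)\ne0\quad\Longleftrightarrow\quad H^1_f(F,V)=0.
\]
For Rankin--Selberg motives of arbitrary rank, work so far has concerned the implication from left to right. Liu, Tian, Xiao, Zhang and Zhu proved it in many cases of the unitary Gan--Gross--Prasad setting \cite{LTXZZ}. The $\mathsf R=\mathbb T$ theorem of Peng and Whitmore \cite{PW} was designed for the orthogonal analogue; see \cite{Pen}. This article is about the other implication, where a cohomology class has to be constructed.

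Since Ribet \cite{Rib}, such classes have been obtained from congruences between cusp forms and forms with reducible Galois representation. Bella\"iche--Chenevier \cite{BC} and Skinner--Urban \cite{SU06} developed this method in higher rank when $V$ is itself automorphic of regular weight. In small rank there are main conjectures \cite{SU14,Hsi,Wan}, and Mundy has a conditional result for symmetric cubes \cite{Mun}. A general Rankin--Selberg product is out of the reach of these works: it is not known to be automorphic, and it may have repeated Hodge--Tate weights.

Fix an odd prime $p$ and an isomorphism $\iota\colon\ovl\Q_p\to\mathbb C$. For $j=1,2$, let $\Pi_j$ be a regular algebraic polarizable cuspidal representation of $\GL_{n_j}(\A_F)$. Write $\Pi_j^u$ for its unitary twist and $\rho_j$ for its $p$-adic Galois representation (see Proposition~\ref{galois}). We suppose that
\[
V=\rho_1\otimes\rho_2^\vee
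\]
has weight $-1$. Then $L(V,0)$ is the central value $L(\frac12,\Pi_1^u\times\Pi_2^{u,\vee})$. We do not require $V$ to be self-dual or conjugate self-dual.

\begin{mainthm}\label{A}
Let $\max(n_1,n_2)\ge2$, and let $\max(n_1,n_2)\ge3$ if $F=\Q$. Assume the following.
\begin{enumerate}
\item[(H1)] Each $\Pi_j$ is $\iota$-ordinary, and each $\rho_j$ is irreducible on $\Gal_{F(\mu_{p^\infty})}$.
\item[(H2)] For every $\tau\colon F\to\ovl\Q_p$, the sets $\HT_\tau(\rho_1)$ and $\HT_\tau(\rho_2)$ are disjoint, and the way in which they interlace depends only on the place of $F$ defined by $\tau$.
\item[(H3)] If $F$ is imaginary, the $p$-adic places of its maximal totally real subfield split in $F$. If $F$ is totally real, then $p>2(n_1+n_2)$, and there is an odd prime $q\ne p$, split completely in $F$, with this property: for all $v\mid q$, both $\Pi_{j,v}$ are unramified, and the Frobenius eigenvalues $\alpha_i$ of $\rho_1\oplus\rho_2$ at $v$ satisfy $\alpha_i/\alpha_{i'}\ne q$ in $\ovl{\mathbb F}_p$ for $i\ne i'$.
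\end{enumerate}
If $L(\frac12,\Pi_1^u\times\Pi_2^{u,\vee})=0$, then $H^1_f(F,V)\ne0$.
\end{mainthm}

\begin{rem*}\leavevmode
\begin{enumerate}
\item The residual representations may be reducible. For totally real $F$, condition (H3) excludes only finitely many $p$, because for a fixed $q$ the algebraic numbers $\alpha_i/\alpha_{i'}-q$ are nonzero by purity.
\item The second half of (H2) is empty if $p$ splits completely in $F$. The first half says that $0$ and $-1$ are not Hodge--Tate weights of $V$. A restriction of this kind is also present in \cite{BC,SU06}. It excludes the minimal weights studied in \cite{LTXZZ}, and our method does not reach them.
\item We use the torsion vanishing theorems of the preprints \cite{AHTW,YZ}. We also use the endoscopic classification for quasi-split groups \cite{Art,Mok}, whose remaining inputs are supplied in \cite{AGIKMS,HD}.
\end{enumerate}
\end{rem*}

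Here is a classical special case. For a newform $f$, let $\rho_f$ be the representation in which geometric Frobenius elements have the Hecke eigenvalues of $f$ as traces.

\begin{maincor}\label{B}
Let $f_1,f_2,f_3$ be non-CM newforms of weights $k_1,k_2,k_3\ge2$, not all equal. Suppose that $k_1+k_2+k_3=2m+2$ is even and that $|(k_1-1)\pm(k_2-1)\pm(k_3-1)|\ne1$ for all signs. Suppose that $L(m,f_1\times f_2\times f_3)=0$. Then
\[
H^1_f\bigl(\Q,\rho_{f_1}\otimes\rho_{f_2}\otimes\rho_{f_3}(m)\bigr)\ne0
\]
whenever the three forms are $\iota$-ordinary and $p$ lies outside a finite set depending on them.
\end{maincor}

We now outline the proof. Put $N=n_1+n_2$, and let $G$ be $\Sp_{2N}$ or $\mathrm U(N,N)$. The $L$-value enters at a single place, the constant term of an Eisenstein series on $\GL_N$, as in the work of Harder and Raghuram \cite{HR}. Its vanishing makes the cohomology of $\GL_N$ restrict to zero on one piece of the boundary. The space for $\GL_N$ is in turn a face of the boundary for $G$, and that piece lies on a corner where two faces meet.

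We choose a point $z$ of the ordinary Hecke algebra of $G$, in general of nondominant weight, with two properties. First, the restriction from the second face also vanishes, so the cohomology of the corner survives in the whole boundary. Second, this cohomology lies on both sides of the middle degree. By vanishing theorems of Caraiani--Scholze type \cite{CS,Kos,AHTW,YZ}, this is only possible if a Hida family of square-integrable forms passes through $z$ (Theorem~\ref{family}). We need neither a $p$-adic $L$-function nor any Fourier coefficient. The idea of moving boundary cohomology to the middle degree by Weyl elements is due to the authors of \cite{ACC}. Euler characteristics were used to detect families of full dimension by Urban \cite{Urb}.

Ribet's lemma then gives a nonzero class in one of several Selmer groups. We remove all the unwanted ones in advance, by twisting $\Pi_1$ and $\Pi_2$ by a common character of finite order. This does not change $V$. The character is provided by Theorem~\ref{twist}, whose numerical hypothesis we check with Thorne's theorem on adjoint Selmer groups \cite{Tho22}. The proof of Theorem~\ref{twist} computes a tame height pairing of the kind introduced by Mazur and Tate \cite{MT}; see also \cite{Nek}. Twists of $p$-power order ramified at well-chosen primes are used for related purposes in \cite{MR,KN,Notes}.

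\subsection{Notation and conventions}

\begin{itemize}
\item $F^+$ is the maximal totally real subfield of $F$, its degree is $d$, and $c$ generates $\Gal(F/F^+)$. We are in \emph{case (R)} if $F=F^+$, and in \emph{case (C)} otherwise. In case (C), the $p$-adic places of $F^+$ always split in $F$.
\item $E\subset\ovl\Q_p$ is a finite extension of $\Q_p$, enlarged when necessary. Its ring of integers is $\cO$, with uniformizer $\varpi$.
\item For a finite set $\Sigma$ of finite places of a number field $k$, the group $\Gal_{k,\Sigma}$ is the Galois group of the largest extension unramified outside $\Sigma$ and $\infty$. We write $\Gal_v$ for a decomposition group. A set of places of $F^+$ also denotes the set of places of $F$ above it.
\item The Artin map sends uniformizers to geometric Frobenius elements. We use it to identify characters of $\Gal_v$ with characters of $F_v^\times$ having relatively compact image.
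\item The cyclotomic character $\ve$ has Hodge--Tate weight $-1$ and weight $-2$.
\item A representation of $\Gal_v$ \emph{has a flag with characters} $\xi_1,\dots,\xi_n$ if it has a stable complete flag with these graded pieces, where $\xi_1$ is the subrepresentation.
\item For $k\ge1$ we put $a(k)=d\lceil k/2\rceil$ in case (R) and $a(k)=dk$ in case (C).
\item A \emph{minimal model} of a perfect complex over a local ring is a bounded complex of finite free modules representing it, whose differentials vanish modulo the maximal ideal.
\end{itemize}

\section{Preliminaries}

\subsection{Automorphic Galois representations}

We begin with the known properties of the $\rho_j$. The terms ``polarizable'' and ``$\iota$-ordinary'' are those of \cite[\S2.1]{BLGGT}.

\begin{prop}\label{galois}
Let $\Pi$ be a regular algebraic polarizable cuspidal representation of $\GL_n(\A_F)$, and let $\varrho$ be its Galois representation.
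\begin{enumerate}
\item We have $\varrho^c\cong\varrho^\vee\otimes\mu$ for a character $\mu$ of $\Gal_{F^+}$ that takes the same value on all complex conjugations. The representation $\varrho$ is de Rham with distinct $\tau$-Hodge--Tate weights. There is $\wt\in\Z$ with $\HT_{\tau c}(\varrho)=\wt-\HT_\tau(\varrho)$ for all $\tau$.
\item At each finite place, $\varrho$ corresponds to $\Pi\otimes|\det|^{(1-n)/2}$ under the local Langlands correspondence and is pure of weight $\wt$. The representation $\Pi^u=\Pi\otimes|\det|^{(\wt-n+1)/2}$ is tempered at every place.
\item If $\Pi$ is $\iota$-ordinary and $v\mid p$, then $\varrho|_{\Gal_v}$ has a flag whose characters have strictly increasing $\tau$-Hodge--Tate weights for every $\tau$ defining $v$.
\item In case (R), complex conjugations have trace $0$ or $\pm1$ on $\varrho$.
\item In case (C), extend $\ad\varrho$ to $\Gal_{F^+}$ by letting complex conjugation act as $X\mapsto-X^*$. Here $*$ is the adjoint for the symmetric pairing given by the polarization. If $\varrho$ is irreducible on $\Gal_{F(\mu_{p^\infty})}$, then $H^1_f(F^+,\ad\varrho)=0$.
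\end{enumerate}
\end{prop}
\begin{proof}
For (1) and (2), see \cite[Theorem~2.1.1]{BLGGT} and \cite{Car12,Car14,Clo}. For (3), see \cite{Ger} and \cite[Theorem~2.4]{Tho15}. Part (4) is \cite[Theorem~1.1]{CLH}, and part (5) is the main theorem of \cite{Tho22}.
\end{proof}

\begin{setup}\label{setup}
From now on, $\Pi_1$ and $\Pi_2$ satisfy the hypotheses of Theorem~\ref{A}.
\begin{itemize}
\item Replacing $(\rho_1,\rho_2)$ by $(\rho_2^\vee,\rho_1^\vee)$ preserves $V$ and the hypotheses. We therefore assume $n_1\ge n_2$. Put $a_j=a(n_j)$. Then $n_1\ge2$ and $a_1\ge2$.
\item Put $\rho=\rho_1\oplus\rho_2$ and $N=n_1+n_2$. The weights $\wt_j$ of the $\rho_j$ satisfy $\wt_2=\wt_1+1$.
\item Put $h=2N+1$ in case (R) and $h=2N$ in case (C). For a representation $\varrho$, put $\varrho'=\varrho^{c,\vee}\otimes\ve^{1-h}$. This operation takes characters of $\Gal_{v^c}$ to characters of $\Gal_v$.
\item For $v\mid p$, let $\gamma_{v,1},\dots,\gamma_{v,N}$ be the characters of $\rho|_{\Gal_v}$ in order of increasing Hodge--Tate weights. This order is well defined by (H2). The characters of $\rho'|_{\Gal_v}$, in increasing order, are $\gamma'_{v,i}:=(\gamma_{v^c,N+1-i})'$.
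\item The \emph{centered weights} of a representation of weight $\wt$ are its Hodge--Tate weights minus $\wt/2$.
\end{itemize}
\end{setup}

\begin{lm}\label{pattern}
Neither $0$ nor $-1$ is a Hodge--Tate weight of $V$. The character $\gamma_{v,i}$ belongs to $\rho_1$ if and only if $\gamma'_{v,i}$ belongs to $\rho_1'$. For each $\tau$, the characters $\gamma_{v,i}$ and $\gamma'_{v,i}$ have the same centered weight, and it increases strictly with $i$.
\end{lm}
\begin{proof}
Let $x\in\HT_\tau(V)$. Then $-1-x\in\HT_{\tau c}(V)$, so $x\ne0,-1$ by (H2). Next, Proposition~\ref{galois}(1) gives $\HT_\tau(\rho_j')=\HT_\tau(\rho_j)+h-1-\wt_j$. Thus $\rho_j$ and $\rho_j'$ have the same centered weights. Write $x$ as a weight of $\rho_1$ minus a weight of $\rho_2$. The corresponding difference is $x+\frac12$ for centered weights, and $x+1$ for $\rho_1'$ and $\rho_2'$. These three numbers have the same sign.
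\end{proof}

\subsection{Groups and parameters}

Let $G_k$ be the isometry group over $F^+$ of the standard antidiagonal skew-Hermitian form on $F^{2k}$. It is $\Sp_{2k}$ in case (R) and $\mathrm U(k,k)$ in case (C). Its symmetric space has complex dimension $D_k$, equal to $dk(k+1)/2$ or $dk^2$ respectively. Put $G=G_N$ and $D=D_N$. The standard parabolic subgroups are block upper triangular. Their Levi factors are
\[
M=\GL_{k_1}\times\dots\times\GL_{k_s}\times G_k,
\]
where the general linear groups are over $F$ and occupy the first $s$ diagonal blocks.

For such a group $H$, write $H_p=H(F^+\otimes\Q_p)$ and let $T$ be the diagonal torus. Let $S$ be a finite set of finite places of $F^+$ containing those above $p$ and those ramified in $F$. Let $\T_H$ be the spherical Hecke algebra over $\cO$ at the places outside $S$; in case (C) we use only the places that split in $F$.

\begin{defi}
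A \emph{point} of $H$ is a homomorphism $\T_H\to\cO$ together with a continuous character $\delta=(\delta_{v,i})$ of $T_p$ with values in $\cO^\times$. Here $v$ runs over the $p$-adic places of $F$.
\begin{enumerate}
\item A point of $\GL_k$ has \emph{type} $\varrho$ if the Frobenius eigenvalues of $\varrho$ are its Satake parameters multiplied by $\|v\|^{(k-1)/2}$, where $\|v\|$ is the norm of the place. Its \emph{parameter} at $v\mid p$ is the sequence $(\delta_{v,i}\ve^{1-i})_{1\le i\le k}$.
\item For $G$, types have dimension $h$. They are defined in the same way, using the standard representation of the dual group and $\|v\|^{(h-1)/2}$. The parameter is the sequence $\xi_{v,1},\dots,\xi_{v,h}$ given by $\xi_{v,i}=\delta_{v,i}\ve^{1-i}$ and $\xi_{v,h+1-i}=(\xi_{v^c,i})'$ for $i\le N$. In case (R), the middle entry is $\ve^{-N}$. The same definition applies to each $G_k$.
\item For a Levi subgroup $M$ of $G$ as above, we twist the type and parameter of the $j$-th general linear factor by $\ve^{k_1+\dots+k_j-h}$. We twist those of $G_k$ by $\ve^{k-N}$.
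\end{enumerate}
\end{defi}

With these conventions, pullback along the unnormalized Satake map $\T_G\to\T_M$ takes the type $(\varrho_1,\dots,\varrho_s;\varrho_0)$ to $\varrho_0\oplus\bigoplus_{j\ge1}(\varrho_j\oplus\varrho_j')$.

Let $W^M$ be the set of minimal length representatives of $W_M\backslash W_G$ for the group $G_p$. An element of $W^M$ is the same as a way of distributing the entries of a parameter of $G$ among the diagonal blocks of $M$. The distribution must preserve the order within each block and respect the symmetry $\xi\mapsto\xi'$.

\subsection{Ordinary cohomology}

This subsection collects what we need from Hida theory. Fix a neat tame level for $H$ that is hyperspecial outside $S$. We form the symmetric space $X_H$ using a maximal compact subgroup and the connected real points of the $\Q$-split center. Let $\fX_H$ be the inverse limit, over all levels at $p$, of the Borel--Serre compactifications of its arithmetic quotients. It has an open stratum $\fX_H^\circ$, and one stratum $Y_Q$ for each proper standard parabolic $Q$. We call a locally closed union of strata \emph{admissible}.

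Let $N_0\subset H_p$ be the group of integral upper unipotent matrices, and let $T^+\subset T_p$ be the monoid that contracts it. For a smooth representation $\sigma$ of $H_p$ on a torsion $\cO$-module, $T^+$ acts on $R\Gamma(N_0,\sigma)$ by Hecke operators. Put
\[
\Ord\sigma=R\Gamma(N_0,\sigma)\otimes_{\cO[T^+]}\cO[T_p].
\]
Let $T_1\subset T_p$ be a torsion-free principal congruence subgroup, deep enough that all $\gamma_{v,i}$ are algebraic on its factors. Put $\Lambda=\cO[[T_1]]$. We use the following facts; see \cite{Hid}, \cite[\S6]{KT} and \cite[\S5.2]{ACC}.

\begin{itemize}
\item (Finiteness.) For $Z$ admissible, the Pontryagin dual of $\Ord R\Gamma_c(Z,E/\cO)$ is a perfect complex over $\Lambda$. We denote its $\Lambda$-linear dual by $C(Z)$. It carries actions of $\T_H$ and $T_p$. Its derived specialization at a character $\kappa\colon T_1\to(\cO/\varpi^m)^\times$ computes the ordinary part of the cohomology of $Z$ with compact supports. This cohomology is taken at a deep Iwahori-type level, with coefficients in the rank one local system defined by $\kappa$.
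\item (Control.) Let $\cV_\lambda$ be the algebraic representation of highest weight $\lambda$, and let $w_0$ be the longest Weyl element. The specialization of $C(Z)[1/p]$ at $(w_0\lambda)^{-1}|_{T_1}$ computes the ordinary part of $H_c^*(Z,\cV_\lambda)$ at a finite level, naturally in $Z$.
\end{itemize}

For $\GL_k$, the control theorem applies at a point whose parameter is algebraic on $T_1$ with strictly increasing Hodge--Tate weights. An $\iota$-ordinary $\Pi$ has an ordinary vector whose parameter is the sequence of characters in Proposition~\ref{galois}(3).

For a point $z$, let $\Lambda_z$ be the completed local ring of $\Lambda[1/p]$ at $\delta|_{T_1}$. It is regular with residue field $E$. The operators from $\T_H$ and $T_p$ generate a finite $\Lambda_z$-algebra of endomorphisms of $C(Z)\otimes_\Lambda\Lambda_z$. So $z$ cuts out a direct summand $C(Z)_z$. We write
\[
H^i(Z)_z=H^i\bigl(C(Z)_z\otimes^L_{\Lambda_z}E\bigr).
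\]
The dimensions of these spaces are the ranks of the terms of a minimal model of $C(Z)_z$. Pullback to a smaller tame level is injective on them. When proving that such a space or a map between them vanishes for a product of groups, we may therefore take a product level and use the K\"unneth formula.

\begin{prop}\label{bruhat}
Let $Q=MU$ be a standard parabolic subgroup of $G$. Let $Z\subset\fX_M$ be admissible, and let $Y(Z)\subset\ovl Y_Q$ be the corresponding union of strata. Then $\T_M$ acts on $C(Y(Z))$, compatibly with $\T_G\to\T_M$.

Let $z$ be a point of $G$, and let $\fn$ be a character of $\T_M$ inducing that of $z$. For $w\in W^M$, let $z_w$ be the point of $M$ with Hecke character $\fn$ whose parameter is that of $z$, distributed according to $w$. Then the summand $C(Y(Z))_{z,\fn}$ has a finite filtration, natural in $Z$, with graded pieces
\[
\bigoplus_gC(Z_g)_{z_w}[-l(w)]\qquad(w\in W^M).
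\]
Here the $Z_g$ are copies of $Z$ at finitely many tame levels, and $\Lambda_{z_w}$ is identified with $\Lambda_z$. The integer
\[
l(w)=\dim_{\Q_p}(U_p\cap wN_0w^{-1})
\]
counts the absolute roots of $\operatorname{Res}_{F^+/\Q}U$ whose entry in the earlier block precedes their entry in the later block, in the parameter of $z$.
\end{prop}
\begin{proof}
At infinite level at $p$, the nilmanifolds attached to $U$ have no higher cohomology with $p$-torsion coefficients. Hence
\[
R\Gamma_c(Y(Z),E/\cO)\cong\bigoplus_g\Ind_{Q_p}^{G_p}R\Gamma_c(Z_g,E/\cO),
\]
where $g$ runs over the tame double cosets, the induction is unnormalized, and $\T_G$ acts through $\T_M$; see \cite[\S3]{NT} and \cite[\S5.4]{ACC}. It remains to compute $\Ord\Ind_{Q_p}^{G_p}\sigma$. This computation is due to Hauseux \cite{Hau}, and is carried out for complexes in \cite[\S5.3]{ACC} for the Siegel parabolic. We recall the argument, which works for every $Q$.

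The Bruhat filtration of $\Ind\sigma$ has as graded pieces the spaces of functions on the cells $Q_pwB_p$ with compact support modulo $Q_p$, where $B$ is the Borel subgroup. A strictly contracting $t\in T^+$ moves any such function, after finitely many steps, to one supported on $Q_pwN_0$. So only the latter functions contribute to $\Ord$. By Shapiro's lemma, their $N_0$-cohomology is the cohomology of $\sigma$ for the group $(N_0\cap M_p)\ltimes U_w$, where $U_w=U_p\cap wN_0w^{-1}$.

The group $U_w$ acts trivially on $\sigma$. On its cohomology, $t$ acts by corestriction. This action is locally nilpotent below the top degree $l(w)$. In the top degree it is the character $\prod_\alpha(\ve\circ\alpha)^{-1}$, where $\alpha$ runs over the roots of $U_w$; see \cite[\S3.5]{Eme}. The graded piece is therefore $\Ord\sigma[-l(w)]$, twisted by this character and conjugated by $w$.

Finally, write $\mathsf r_G,\mathsf r_M,\mathsf r_U$ for the half sums of positive roots. Then $w\mathsf r_G=\mathsf r_M-\mathsf r_U+\sum_\alpha\alpha$. Up to the common factor $\ve^{(1-h)/2}$, our parameters are $\delta\ve^{\mathsf r_G}$ for $G$ and $\delta\ve^{\mathsf r_M-\mathsf r_U}$ for $M$. So they correspond under $w$.
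\end{proof}

\begin{prop}\label{classical}
Let $H=\GL_k$, let $\lambda$ be a dominant weight, and work at a finite level $K$.
\begin{enumerate}
\item If $Z$ is admissible, every Hecke eigensystem in $H^*_c(Z,\cV_\lambda)$ belongs to a unique isobaric automorphic representation. It has the infinitesimal character of $\cV_\lambda^\vee$. If $Z\subset\ovl Y_P$ and $P$ has $s$ blocks, it has at least $s$ cuspidal summands.
\item Let $\Pi$ be cuspidal with this infinitesimal character. Its generalized eigenspace in the cohomology of the open stratum, with or without compact supports, is
\[
(\Pi^\infty)^K\otimes{\textstyle\bigwedge^{*-b}}\mathbb C^{a(k)-1},\qquad 2b+a(k)-1=\dim X_H.
\]
In case (R) with $k$ odd, this requires the central character of $\Pi$ to have a prescribed sign at each real place. Otherwise the eigenspace is zero.
\item The interior cohomology of $\cV_\lambda$ vanishes unless $\lambda_{\tau,i}+\lambda_{\tau c,k+1-i}$ is independent of $\tau$ and $i$. This imposes $a(k)-1$ independent linear conditions on $\lambda$.
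\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from \cite{Fra} and Kostant's theorem, and uniqueness from \cite{JS}. For (2), combine (1) with \cite{FS} and \cite[Lemme~3.14]{Clo}. For (3), see \cite[II.6.12]{BW}.
\end{proof}

\subsection{Cohomology of Shimura varieties}

We state two results for the groups $G_k$.

\begin{defi}
A point of $G_k$ is \emph{generic} if there is an odd prime $q$, split completely in $F$ and with no place of $S$ above it, such that no root of the dual group takes the value $q$ on a Satake parameter above $q$. In case (R) we require this modulo $\varpi$, and we also require $p>2k$.
\end{defi}

\begin{prop}\label{vanishing}
Let $z$ be a generic point of $G_k$, with $k\ge2$. Then $H^i(\fX_{G_k})_z=0$ for $i<D_k$, and $H^i(\fX_{G_k}^\circ)_z=0$ for $i>D_k$.
\end{prop}
\begin{proof}
At principal congruence levels, the space for $G_k$ is a union of components of a Shimura variety for the similitude group.

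In case (R), the main theorem of \cite{YZ} states that the generic part of its mod $p$ cohomology vanishes below $D_k$, and that the generic part with compact supports vanishes above $D_k$. It requires $p$ to exceed the Coxeter number $2k$.

In case (C), let $\Delta$ be the Hecke operator $\prod_{v\mid q}\prod_{i\ne j}(\alpha_{v,i}/\alpha_{v,j}-q)$, written in terms of Satake parameters. By the theorem in \cite[\S2.2]{AHTW}, the cohomology groups in the same ranges, with coefficients in $\cO/\varpi^m$, are killed by a nonzero integer multiple of a power of $\Delta$. This operator is independent of $m$ and of the level away from $q$, and it is nonzero at $z$.

By the Hochschild--Serre spectral sequence, both statements extend to local systems that become trivial at a deeper level away from $q$. For compact supports one uses the homological form of this spectral sequence. In case (C), the annihilator is replaced by a fixed power of itself. Now take the local systems defined by $z$ modulo $\varpi^m$, pass to the limit over $m$, and invert $p$.
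\end{proof}

\begin{prop}\label{points}
Let $y$ be a point of $G$ occurring in the interior cohomology of $\cV_\lambda$, with $\lambda$ regular. Then $y$ has type $\varrho_y$ for a semisimple representation $\varrho_y$ of $\Gal_{F,S}$ that is pure of weight $h-1$. For $v\mid p$, it has a flag whose characters are the parameter of $y$. These characters are de Rham, with strictly increasing Hodge--Tate weights.
\end{prop}
\begin{proof}
The point $y$ comes from a discrete automorphic representation $\pi$. As $\lambda$ is regular, no two entries of the infinitesimal character differ by $1$. So the transfer of $\pi$ to $\GL_h$ given by \cite{Art,Mok} is an isobaric sum of cuspidal representations that are (conjugate) self-dual. Each of them is regular algebraic up to a power of $|\det|^{1/2}$. Proposition~\ref{galois} now gives $\varrho_y$ and its purity.

For $v\mid p$, the Jacquet module of $\pi_v$ contains the smooth character underlying $\delta$. By local--global compatibility, $\varrho_y|_{\Gal_v}$ and $\bigoplus_i\xi_{v,i}$ have the same semisimplified Weil--Deligne representation. They also have the same Hodge--Tate weights. The Newton and Hodge polygons therefore agree, and weak admissibility gives the flag, as in \cite[Theorem~2.4]{Tho15}.
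\end{proof}

\section{Selmer groups}

\subsection{Local conditions}

\begin{defi}
Let $k$ be a number field, and let $\Sigma$ contain its $p$-adic places. Let $W$ be a representation of $\Gal_{k,\Sigma}$ over $E$, with a $\Gal_v$-stable subspace $W_v^+$ for each $v\mid p$. Put
\[
\Sel_\Sigma(W)=\ker\Bigl(H^1(\Gal_{k,\Sigma},W)\to\bigoplus_{v\mid p}H^1(\Gal_v,W/W_v^+)\Bigr).
\]
We call $W$ \emph{deficient} if
\[
\sum_{v\mid p}[k_v:\Q_p]\dim W_v^+\le\sum_{v\mid\infty}\dim W^{\Gal_v}.
\]
The \emph{standard condition} takes for $W_v^+$ the largest subrepresentation all of whose Hodge--Tate weights are negative. When we twist $W$ by a character, we keep the subspaces $W_v^+$.
\end{defi}

\begin{lm}\label{bk}
For the standard condition, $\Sel_\Sigma(V)\subset H^1_f(F,V)$.
\end{lm}
\begin{proof}
Let $v\nmid p$. Both $V$ and $V^\vee(1)$ are pure of weight $-1$ at $v$, so they have no $\Gal_v$-invariants. Hence $H^1(\Gal_v,V)=0$.

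Let $v\mid p$. By Lemma~\ref{pattern}, the Hodge--Tate weights of $V_v^+$ are at most $-2$. So $H^2(\Gal_v,V_v^+)=0$, and the dimension formula of \cite[\S3]{BK} gives $H^1_f(\Gal_v,V_v^+)=H^1(\Gal_v,V_v^+)$.
\end{proof}

\begin{lm}\label{deficient}
Let $W$ be an irreducible summand of $\Ind_F^{F^+}\ad\rho_j$, with the standard condition. Let $\chi$ be a character of $\Gal_{F^+}$ that takes the same value on all complex conjugations. Then $W\otimes\chi$ is deficient.
\end{lm}
\begin{proof}
In case (C), put $F'=F$. In case (R), let $F'$ be a quadratic CM extension of $F$ that ramifies at some place $v\nmid p$ where $\Pi_j$ is unramified. The base change of $\Pi_j$ to $F'$ is cuspidal, and $\rho_j$ stays irreducible over $F'(\mu_{p^\infty})$. Let $\mathcal A$ be the extension of $\ad\rho_j|_{\Gal_{F'}}$ to $\Gal_{F^+}$ from Proposition~\ref{galois}(5). After a twist by the totally odd quadratic character of $F'/F^+$ if necessary, $W$ is a summand of $\mathcal A$.

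For a summand $W$ of $\mathcal A$, let $\nu(W)$ be its number of negative Hodge--Tate weights, counted over all embeddings. Let $d_\pm(W)$ be the sum over the real places of the dimensions of the $\pm1$-eigenspaces of complex conjugation. We must prove $\nu(W)\le d_+(W)$ and $\nu(W)\le d_-(W)$.

Global duality \cite[II.2.2]{FPR} gives
\[
\dim H^1_f(W)-\dim H^1_f(W^\vee(1))=\dim H^0(W)-\dim H^0(W^\vee(1))+\nu(W)-d_+(W).
\]
Here $H^1_f(W)=0$ by Proposition~\ref{galois}(5), and $H^0(W^\vee(1))=0$ by weights. Hence $\nu(W)\le d_+(W)$. For $\mathcal A$ itself both numbers equal $dn_j(n_j-1)/2$, so equality holds for every summand. Since $W^\vee$ is also a summand, $W$ has $d_+(W)$ positive Hodge--Tate weights too. Thus $d\dim W\ge2d_+(W)$, which gives $d_-(W)\ge d_+(W)=\nu(W)$.
\end{proof}

\subsection{Twists with trivial Selmer group}

The result of this subsection is purely Galois-theoretic.

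\begin{thm}\label{twist}
Let $k$ be a number field, and let $S$ contain its $p$-adic places. Let $W_1,\dots,W_s$ be absolutely irreducible deficient representations of $\Gal_{k,S}$, and let $e_1,\dots,e_s\in\{\pm1,\pm2\}$. For every sufficiently large prime $\ell$, there are a finite set $\Sigma\supset S$ and a character $\theta$ of $\Gal_{k,\Sigma}$ of finite odd order such that
\begin{enumerate}
\item $\theta|_{\Gal_v}$ is unramified of order $\ell$ for every $v\in S$;
\item $\Sel_\Sigma(W_j\otimes\theta^{e_j})=0$ for every $j$.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Step 1: a minimal twist.} Let $\ell>p$ be a prime that does not divide the order of the image of $\Gal_k$ on the reduction of a fixed lattice in $\bigoplus W_j$. By the Grunwald--Wang theorem, there is a character $\theta_0$ of order $\ell$ that satisfies (1) and is ramified at some place outside $S$. Choose $\phi_0$ in the inertia group at that place, generating a pro-$\ell$ group, with $\theta_0(\phi_0)\ne1$.

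Consider the pairs $(\Sigma,\theta)$, with $\theta$ unramified outside $\Sigma\supset S$, such that
\begin{itemize}
\item $\theta/\theta_0$ has $p$-power order and is trivial on $\Gal_v$ for $v\in S$;
\item $\theta_0$ is nontrivial on $\Gal_v$ for every $v\in\Sigma$.
\end{itemize}
Choose one for which $r=\sum_j\dim\Sel_\Sigma(W_j\otimes\theta^{e_j})$ is least. We suppose $r>0$ and derive a contradiction.

Let $L_j\subset W_j\otimes\theta^{e_j}$ be the twisted lattice, with the induced saturated submodules $L_{j,v}^+$. Put $L=\bigoplus L_j$. For each $v\in\Sigma$, some element of $\Gal_v$ acts trivially on $\mu_p$ and acts on each $L_j/\varpi$ by a nontrivial scalar. So $H^0$ and $H^2$ of $\Gal_v$ vanish on all subquotients of $L$, and $H^1$ also vanishes if $v\nmid p$. The element $\phi_0$ acts trivially on $\mu_{p^\infty}$, and acts on each $L_j$ by a scalar of order $\ell$.

\emph{Step 2: a function on the Galois group.} Fix $j$ with a nonzero Selmer group. As $W_j$ is deficient and $\theta$ is trivial on complex conjugations, global duality shows that the dual Selmer group is nonzero too. Choose cocycles $x$ and $x'$ on $\Gal_{k,\Sigma}$, with values in $L_j$ and $L_j^\vee(1)$, representing nontorsion Selmer classes. After scaling, they come from $L_{j,v}^+$ and from its annihilator at each $v\mid p$.

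The class $x\cup x'\in H^2(\Gal_{k,\Sigma},\cO(1))$ is locally trivial, hence torsion by the finiteness of the class group. After scaling again, we can write $x\cup x'=\partial\beta$ for a continuous cochain $\beta$. For $\phi\in\Gal_{k,\Sigma}$ such that $\phi-1$ is invertible on $L_j$, put
\[
\mathsf h(\phi)=\bigl\langle(\phi-1)^{-1}x(\phi),x'(\phi)\bigr\rangle-\beta(\phi)\in\cO(1).
\]

Let $\Gamma$ be the kernel of the action of $\Gal_{k,\Sigma}$ on $L$ and $\mu_{p^\infty}$. The image of $\phi_0$ is central in $\Gal_{k,\Sigma}/\Gamma$. It acts on $L_j$ and $L_j^\vee(1)$ by two distinct nontrivial scalars. By inflation--restriction, $x$ and $x'$ are therefore nonzero homomorphisms on $\Gamma$. By irreducibility, the image of $(x,x')|_\Gamma$ spans $(L_j\oplus L_j^\vee(1))[1/p]$. So there are $g_1,g_2\in\Gamma$ with
\[
\langle x(g_1),x'(g_2)\rangle-\langle x(g_2),x'(g_1)\rangle\ne0.
\]
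The cocycles $x$ and $x'$ vanish on the commutator $[g_1,g_2]$. The identity $\partial\beta=x\cup x'$ then shows that the displayed number equals $\mathsf h(\phi_0[g_1,g_2])-\mathsf h(\phi_0)$. Hence $\mathsf h(\phi)\ne0$ for some $\phi\in\{\phi_0,\phi_0[g_1,g_2]\}$.

\emph{Step 3: a new prime.} Let $\mathcal C$ be the mapping fiber of
\[
R\Gamma(\Gal_{k,\Sigma},L)\to\bigoplus_{v\mid p}R\Gamma(\Gal_v,L/L_v^+).
\]
Let $f\in\cO$ generate the Fitting ideal of the torsion submodule of $H^2(\mathcal C)$. Choose $m$ with $f\,\mathsf h(\phi)\not\equiv0\pmod{p^m}$.

Let $k'$ be the extension of $k(\mu_{p^m})$ generated by the $p^m$-th roots of those elements of $k^\times$ whose valuations outside $\Sigma$ are divisible by $p^m$. It is a finite abelian $p$-extension of $k(\mu_{p^m})$, unramified outside $\Sigma$. So $\phi_0$ and $[g_1,g_2]$ act trivially on $k'$. By the Chebotarev density theorem, there is a prime $\fq\notin\Sigma$ with a Frobenius element $\phi_\fq$ so close to $\phi$ that
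\begin{itemize}
\item $\fq$ splits completely in $k'$, and $\theta_0(\phi_\fq)\ne1$;
\item $\phi_\fq$ acts on $L/\varpi$ as $\phi_0$ does, and $f\,\mathsf h(\phi_\fq)\not\equiv0\pmod{p^m}$.
\end{itemize}
Because $\fq$ splits in $k'$, class field theory gives a homomorphism $\eta\colon\Gal_{k,\Sigma\cup\{\fq\}}\to\Delta=\Z/p^m$ that is totally ramified at $\fq$ and trivial on $\Gal_v$ for all $v\in\Sigma$.

\emph{Step 4: deforming $x$.} Form the analogue of $\mathcal C$ for the set $\Sigma\cup\{\fq\}$ and the module $\bigoplus_iL_i\otimes\cO[\Delta]$, where the action on the $i$-th summand is twisted by $e_i\eta$. This complex is perfect over the local ring $\cO[\Delta]$, and its formation commutes with base change \cite{Nek}. By the vanishing in Step~1, it is represented by one matrix $\Phi\colon\cO[\Delta]^u\to\cO[\Delta]^{u'}$ in degrees $1$ and $2$. Its specialization at the trivial character is $\mathcal C$, because the local cohomology at $\fq$ vanishes. So we can choose bases in which this specialization is
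\[
\Phi_0=\begin{pmatrix}\Psi&0\\0&0\end{pmatrix},
\]
with $\Psi$ square of size $u-r$ and $\det\Psi=f$.

By the minimality of $r$, the matrix $\Phi$ has rank at most $u-r$ at every character of $\Delta$. As $\cO[\Delta]$ is reduced, all minors of size $u-r+1$ are zero. Map $\cO[\Delta]$ to $(\cO/p^m)[t]/(t^2)$ by sending the generator $1\in\Delta$ to $1+t$. Write the image of $\Phi$ as $\Phi_0+t\Phi_1$. The minors that border $\Psi$ show that $f$ kills the lower right block of $\Phi_1$. Hence $f\Phi_1x$ lies in the image of $\Phi_0$ modulo $p^m$. So $fx$ lifts to a Selmer class over $(\cO/p^m)[t]/(t^2)$.

Replace $\eta$ by its unit multiple $e_j\eta$. We have found a cocycle $fx+t\zeta$, where $\zeta$ is a cochain with values in $L_j/p^m$ and
\[
\partial\zeta=-f\,\eta\cup x.
\]
At each $v\mid p$, the restriction of $\zeta$ is a cocycle whose class comes from $L_{j,v}^+/p^m$.

\emph{Step 5: reciprocity.} The cochain
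\[
\omega=\zeta\cup x'-f\,\eta\cup\beta
\]
is a $2$-cocycle with values in $(\cO/p^m)(1)$. So the sum of its local invariants is zero. At $v\in\Sigma$ we have $\eta=0$, and the invariant is that of $\zeta\cup x'$. It vanishes for $v\nmid p$ because $H^1(\Gal_v,L_j/p^m)=0$, and for $v\mid p$ by orthogonality. The real places contribute nothing, since $p$ is odd. Hence the invariant at $\fq$ is zero.

On $\Gal_\fq$ we have $x=\partial b$, where $b=(\phi_\fq-1)^{-1}x(\phi_\fq)$. Therefore
\[
\omega=(\zeta-f\,\eta\cup b)\cup x'+f\,\eta\cup(b\cup x'-\beta).
\]
The first bracket is a cocycle, and it is a coboundary because $H^1(\Gal_\fq,L_j/p^m)=0$. The second bracket is an unramified cocycle with value $\mathsf h(\phi_\fq)$ at $\phi_\fq$. Since $\eta$ is totally ramified at $\fq$, the invariant of $\omega$ is a unit multiple of $f\,\mathsf h(\phi_\fq)$. This is nonzero modulo $p^m$, a contradiction.
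\end{proof}

\subsection{A point in general position}\label{position}

We now define the point at which we shall localize. For $v\mid p$ and $1\le i\le N$, put
\[
(\mathsf e_{v,i},\mathsf l_{v,i})=
\begin{cases}
(\gamma'_{v,i},\gamma_{v,i})&\text{if $\gamma_{v,i}$ belongs to $\rho_1$,}\\
(\gamma_{v,i},\gamma'_{v,i})&\text{if $\gamma_{v,i}$ belongs to $\rho_2$.}
\end{cases}
\]
Consider the sequence
\begin{equation}\label{seq}
\mathsf e_{v,1},\ \mathsf l_{v,1},\ \mathsf e_{v,2},\ \mathsf l_{v,2},\ \dots,\ \mathsf e_{v,N},\ \mathsf l_{v,N},
\end{equation}
with $\ve^{-N}$ inserted in the middle in case (R). By Lemma~\ref{pattern}, it has the symmetry required of a parameter of $G$.

\begin{defi}\label{defz}
Let $Q$ be the standard parabolic subgroup of $G$ with Levi factor $M=\GL_{n_2}\times\GL_{n_1}$. Let $\fn$ be the character of $\T_M$ of type $(\rho_2,\rho_1)$. Let $z$ be the point of $G$ whose Hecke character is induced by $\fn$ and whose parameter is \eqref{seq}.

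The type of $z$ is the sum of the \emph{late} constituents $\rho_1,\rho_2'$ and the \emph{early} constituents $\rho_1',\rho_2$. In case (R) there is a fifth constituent $\ve^{-N}$, which we count as early. The local characters of the late constituents are the $\mathsf l_{v,i}$.

For $A$ late and $B$ early, let $\Hom(B,A)_v^+$ consist of the maps that send each step of the flag of $B$ into the part of the flag of $A$ that precedes it in \eqref{seq}.
\end{defi}

By Proposition~\ref{galois}(1), we have $\rho_j\cong\rho_j'\otimes\chi_j$, where $\chi_j$ is a character of $\Gal_{F^+}$ of constant sign. The representations $\Hom(B,A)$ are listed below. The last column gives the power of $\theta$ by which each is twisted when both $\rho_j$ are twisted by a character $\theta$ of $\Gal_{F^+}$.
\begin{equation}\label{table}
\begin{array}{c|c|c|c}
(A,B)&\Hom(B,A)&\text{local condition}&e\\\hline
(\rho_1,\rho_2)&V&\text{standard}&0\\
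(\rho_2',\rho_1')&V^c&\text{standard}&0\\
(\rho_1,\rho_1')&\ad\rho_1\otimes\chi_1&\text{standard for }\ad\rho_1&2\\
(\rho_2',\rho_2)&\ad\rho_2\otimes\chi_2^{-1}&\text{standard for }\ad\rho_2&-2\\
(\rho_1,\ve^{-N})&\rho_1\otimes\ve^N&\text{of dimension }\lfloor n_1/2\rfloor&1\\
(\rho_2',\ve^{-N})&\rho_2'\otimes\ve^N&\text{of dimension }\lfloor n_2/2\rfloor&-1
\end{array}
\end{equation}
The last two rows occur only in case (R).

\begin{prop}\label{general}
After twisting $\Pi_1$ and $\Pi_2$ by a common character of finite order, we can choose $S$ so that they are unramified outside $S$ and the following hold.
\begin{enumerate}
\item[(P1)] The cuspidal representation of $M$ of type $(\rho_2,\rho_1)$ satisfies the sign condition in Proposition~\ref{classical}(2).
\item[(P2)] For each $v\mid p$, the entries of \eqref{seq} are distinct. Moreover, let $I,J,I'$ be subsets of $\{1,\dots,N\}$ with $\#I+\#J=\#I'$. If $\prod_I\gamma_{v,i}\prod_J\gamma'_{v,i}=\prod_{I'}\gamma_{v,i}$, then $J$ is empty.
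\item[(P3)] The point $z$ is generic.
\item[(P4)] $\Sel_S(\Hom(B,A))=0$ in all rows of \eqref{table} except possibly the first two.
\end{enumerate}
\end{prop}
\begin{proof}
In case (R), take $q$ as in (H3). In case (C), take any odd prime $q\ne p$ that splits completely in $F$ and above which the $\Pi_j$ are unramified. By purity, no quotient of two Frobenius eigenvalues of $\rho$ above $q$ equals $q$.

Condition (P1) is only relevant in case (R). There, a representation of odd dimension has even weight, so at most one $n_j$ is odd. We obtain (P1) by twisting with a quadratic character that has suitable signs and is unramified above $q$.

Let $S_0$ be a finite set of finite places of $F^+$. We require it to contain the places above $pq$, the places where $F/F^+$ or some $\Pi_j$ ramifies, and one further place, which allows a neat level. Induce the representations in the third and fourth rows of \eqref{table} to $F^+$, and decompose them into absolutely irreducible summands. The local conditions are compatible with this decomposition. Each summand is deficient by Lemma~\ref{deficient}. The last two rows are irreducible, and they are deficient by Proposition~\ref{galois}(4).

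Apply Theorem~\ref{twist} to all these representations, with $k=F^+$, the set $S_0$, and the exponents $e$. Twist by the resulting $\theta$, and let $S$ be $\Sigma$ with the places above $q$ removed. Shapiro's lemma gives (P4). Condition (P1) persists because $\theta$ has odd order.

The $\gamma_{v,i}$ are distinct, and so are the $\gamma'_{v,i}$. The roots of the Levi subgroup $\GL_N$ already satisfy the genericity condition. Any other failure of (P2) or (P3) is therefore an equation in which a power $\theta^n|_{\Gal_v}$, with $0<|n|\le2N$ and $v\in S_0$, equals a member of a finite list of characters, possibly after reduction modulo $\varpi$. This list does not depend on $\ell$. Since $\theta|_{\Gal_v}$ has order $\ell$, no such equation holds for large $\ell$.
\end{proof}

\section{An Eisenstein congruence}

In this section we show that a central zero makes a family of square-integrable forms pass through $z$.

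\begin{setup}\label{setup2}\leavevmode
\begin{itemize}
\item We assume (P1)--(P4), and that $L(\frac12,\Pi_1^u\times\Pi_2^{u,\vee})=0$.
\item We fix a neat tame level for $G$, hyperspecial outside $S$. We take it small enough that the representation in (P1) has nonzero fixed vectors at the induced tame level of $M$.
\item $Q_1$ and $Q_2$ are the standard maximal parabolic subgroups with Levi factors $M_1=\GL_N$ and $M_2=\GL_{n_2}\times G_{n_1}$. Thus $Q=Q_1\cap Q_2$ and $\ovl Y_Q=\ovl Y_{Q_1}\cap\ovl Y_{Q_2}$.
\item $\fn_j$ is the character of $\T_{M_j}$ induced by $\fn$.
\end{itemize}
\end{setup}

\begin{thm}\label{family}
The $\Lambda_z$-module $H^D(C(\fX_G)_z)$ is torsion-free, and the natural map
\[
H^D\bigl(C(\fX_G^\circ)_z\bigr)\to H^D\bigl(C(\fX_G)_z\bigr)
\]
is nonzero.
\end{thm}

The proof occupies the next three subsections.

\subsection{Eisenstein cohomology of general linear groups}

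This is the only place where we use the $L$-value. Let $P\subset M_1=\GL_N$ be the standard parabolic subgroup with Levi factor $M$. By (H2), the Hodge--Tate weights of $\rho$ are distinct, so they define a dominant weight $\lambda$ of $M_1$.

\begin{prop}\label{eisenstein}
At every finite level, the composite
\[
H^*(\fX_{M_1},\cV_\lambda)\to H^*(\ovl Y_P,\cV_\lambda)\to H^*(\ovl Y_P,\cV_\lambda)_\fn
\]
of restriction and projection is zero.
\end{prop}
\begin{proof}
We use complex coefficients. In case (R) we pass to the finite cover defined by the connected maximal compact subgroup, so that all manifolds are oriented.

Consider the cohomology of the boundary of $\fX_{M_1}$, localized at $\fn_1$. By Proposition~\ref{classical}(1), only strata with two blocks contribute, and only through the cuspidal cohomology of their Levi factors. So this localization is a direct sum $H_{21}\oplus H_{12}$, whose summands have types $(\rho_2,\rho_1)$ and $(\rho_1,\rho_2)$. The target in the proposition is $H_{21}$.

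For the coefficients $\cV_\lambda^\vee$ and the dual eigensystem we get a similar sum $H_{21}^\vee\oplus H_{12}^\vee$. Poincar\'e duality on the boundary pairs $H_{21}^\vee$ perfectly with $H_{21}$ and trivially with $H_{12}$. By Stokes' theorem, two classes that extend to $\fX_{M_1}$ pair to zero. So it suffices to show that every class $(\alpha,0)$ with $\alpha\in H_{21}^\vee$ extends.

Since $\wt_2=\wt_1+1$, the summand $H_{21}$ is attached to the normalized induction from $P$ of $\Pi_2^u|\det|^{-1/4}\boxtimes\Pi_1^u|\det|^{1/4}$, up to a common twist. Up to the inverse twist, $H_{21}^\vee$ is then attached to the value at $s=\frac12$ of the normalized induction
\[
I(s)=\Ind_P^{\GL_N}\bigl(\Pi_2^{u,\vee}|\det|^{s/2}\boxtimes\Pi_1^{u,\vee}|\det|^{-s/2}\bigr).
\]
Every $\alpha\in H_{21}^\vee$ is represented by a relative Lie algebra cocycle with values in $I(\frac12)\otimes\cV_\lambda^\vee$; see \cite[III.3.3]{BW} and \cite{Sch}.

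On a factorizable vector, the global intertwining operator of $I(s)$ is
\[
\frac{L^\Sigma(s,\Pi_1^u\times\Pi_2^{u,\vee})}{L^\Sigma(s+1,\Pi_1^u\times\Pi_2^{u,\vee})}\bigotimes_{v\in\Sigma}M_v(s),
\]
where $\Sigma$ is a large finite set of places including the infinite ones. All local components are tempered. So the $M_v(s)$ are holomorphic for $\operatorname{Re}s>0$, and the local $L$-factors are finite and nonzero there. The denominator is nonzero at $s=\frac12$. The operator therefore vanishes at $s=\frac12$.

It follows that the Eisenstein series attached to $I(s)$ are holomorphic at $s=\frac12$, and that their constant terms there reduce to the inducing sections \cite[II.1.7, IV.1]{MW}. Applying the Eisenstein series to the cocycle for $\alpha$ gives a closed form on the locally symmetric space. Its restrictions to the boundary faces are computed by its constant terms \cite[\S1]{Sch}. So its boundary class is $(\alpha,0)$.
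\end{proof}

\subsection{The corner}

We first determine which Weyl elements contribute in Proposition~\ref{bruhat}.

\begin{lm}\label{unique}
Let $\varrho\in\{\rho_1,\rho_2,\rho\}$. Let $y$ be a point of type $\varrho$ of a factor $\GL_k$ of a Levi subgroup of $G$. Suppose that its parameter at each $v\mid p$ is a subsequence of \eqref{seq}, not containing the middle entry in case (R). If $H^*(Z)_y\ne0$ for some admissible $Z\subset\fX_{\GL_k}$, then this subsequence consists of the characters of $\varrho|_{\Gal_v}$.
\end{lm}
\begin{proof}
The finite id\`eles of $F$ act on $H^*(Z)_y$ through the center. The subgroup $F^\times$ acts trivially, since it acts on $Z$ by translations in the real center, which are equivariantly homotopic to the identity. So there is a continuous eigencharacter that is trivial on $F^\times$. It is determined by the type of $y$, by the Chebotarev density theorem. Restricting it to $F_v^\times$ shows that the product of the entries of the parameter is $\det\varrho|_{\Gal_v}$. By (P2), no $\gamma'_{v,i}$ is an entry. This settles the case $\varrho=\rho$.

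Now let $\varrho=\rho_j$. The parameter is a subsequence of $(\gamma_{v,i})_i$, so its Hodge--Tate weights increase strictly. By the control theorem and Proposition~\ref{classical}(1), these weights are given by the infinitesimal character of $\Pi_j$. So they are the Hodge--Tate weights of $\rho_j$, and they determine the subsequence.
\end{proof}

By this lemma, only one $w$ can contribute in Proposition~\ref{bruhat} for each of the pairs $(Q_1,\fn_1)$, $(Q_2,\fn_2)$ and $(Q,\fn)$. In each of these cases the proposition therefore gives an isomorphism, natural in $Z$.

\begin{prop}\label{corner}
Put $\cK=C(Y_Q)_{z,\fn}$.
\begin{enumerate}
\item The map $\cK\to C(\ovl Y_Q)_{z,\fn}$ is an isomorphism.
\item There is an integer $m\ge1$ such that $\dim H^{D-a_1+i}(Y_Q)_{z,\fn}=m\binom{a_1+a_2-2}{i}$ for all $i\in\Z$.
\item The cohomology of $\cK$ is $\Lambda_z$-torsion.
\item In a minimal model of $\cK[-1]$, the differential from degree $D-1$ to degree $D$ is nonzero.
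\end{enumerate}
\end{prop}
\begin{proof}
Let $w$ be the contributing Weyl element. Then $z_w$ is the classical point of the cuspidal representation in (P1). By the control theorem and Proposition~\ref{classical}(1), it does not occur in the boundary of $\fX_M$. This gives (1).

By Proposition~\ref{classical}(2), the dimensions in (2) are $m\binom{a_1+a_2-2}{i}$, starting in degree $b_1+b_2+l(w)$. Here $2b_j=\dim X_{\GL_{n_j}}-a_j+1$. We have $m\ge1$ by (P1), by ordinarity, and by our choice of level. It remains to compute $l(w)$.

Let $U$ be the unipotent radical of $Q$, viewed over $\Q$. To each absolute root of $U$ attach the difference of the centered weights of its two entries. By Lemma~\ref{pattern}, the sequence \eqref{seq} is ordered by centered weight. The difference is zero exactly for the roots that join $\gamma_{v,i}$ to $\gamma'_{v,i}$. There are $a_j$ such roots belonging to $\rho_j$. The entry in the earlier block is $\gamma_{v,i}$, and it comes first in \eqref{seq} exactly when it belongs to $\rho_2$. So these roots contribute $a_2$ to $l(w)$.

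The remaining differences form a multiset that is stable under negation. In case (R), this holds because the centered weights of each $\rho_j$ are symmetric about zero. In case (C), the pairs of blocks $(\rho_2,\rho_1)$ and $(\rho_1',\rho_2')$ give opposite differences, while $\rho$ and $\rho'$ have the same centered weights. Hence
\[
l(w)=a_2+\tfrac12(\dim U-a_1-a_2).
\]
Since $2D=\dim X_{\GL_{n_1}}+\dim X_{\GL_{n_2}}+2+\dim U$, we get $b_1+b_2+l(w)=D-a_1$. This proves (2).

Suppose that (3) fails. At $z_w$, the map $C(\fX_M^\circ)\to C(\fX_M)$ is an isomorphism. So for some tame level it is nonzero on cohomology after tensoring with $\Frac\Lambda$. It then remains nonzero on cohomology after specialization at any weight outside a proper closed subset of $\Spec\Lambda$. Because $a_1\ge2$, the dominant weights that violate the condition of Proposition~\ref{classical}(3) for $\GL_{n_1}$ are Zariski dense. At such weights the interior cohomology vanishes, a contradiction.

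By (3), a minimal model of $\cK[-1]$ becomes exact over $\Frac\Lambda_z$. By (2), the differential in (4) then has rank
\[
m\sum_{i=0}^{a_1-2}(-1)^{a_1-2-i}\binom{a_1+a_2-2}{i}=m\binom{a_1+a_2-3}{a_1-2}.
\]
This is positive because $a_1\ge2$ and $a_2\ge1$.
\end{proof}

\begin{prop}\label{isolated}
For $j=1,2$, the map $H^*(\ovl Y_{Q_j})_z\to H^*(\ovl Y_Q)_{z,\fn}$ is zero.
\end{prop}
\begin{proof}
The map factors through $H^*(\ovl Y_{Q_j})_{z,\fn_j}$. We apply Proposition~\ref{bruhat} to $Q_j$, taking for $Z$ first $\fX_{M_j}$ and then the closure of its stratum for $Q\cap M_j$.

For $j=1$, the point $z_w$ has parameter $(\gamma_{v,i})_i$. By the control theorem, our map is a summand of a sum of maps of the kind in Proposition~\ref{eisenstein}. So it is zero.

For $j=2$, write $z_w=(y_2,y_1)$, where $y_1$ is a point of $G_{n_1}$. Let $R$ be the Siegel parabolic subgroup of $G_{n_1}$. By the K\"unneth formula, it suffices to prove that
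\[
H^*(\fX_{G_{n_1}})_{y_1}\to H^*(\ovl Y_R)_{y_1,\rho_1}
\]
is zero. Here the last subscript means that the Levi factor of $R$ has type $\rho_1$. The point $y_1$ is generic by (P3). So the source lives in degrees at least $D_{n_1}$, by Proposition~\ref{vanishing}.

The parameter of $y_1$ is \eqref{seq} with the characters of $\rho_2$ and $\rho_2'$ deleted. We compute the target by Lemma~\ref{unique} and the count in the proof of Proposition~\ref{corner}(2), with $\rho_2$ omitted. If $U_R$ is the unipotent radical of $R$, the shift is $\frac12(\dim U_R-a_1)$, and $2D_{n_1}=\dim X_{\GL_{n_1}}+1+\dim U_R$. So the target lives in degrees $D_{n_1}-a_1,\dots,D_{n_1}-1$. The two ranges are disjoint.
\end{proof}

\subsection{Crossing the middle degree}

\begin{proof}[Proof of Theorem~\ref{family}]
Let $\partial\fX_G$ be the boundary, and put
\[
\Omega=Y_{Q_1}\cup Y_Q\cup Y_{Q_2},\qquad Z=\ovl Y_{Q_1}\cup\ovl Y_{Q_2}.
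\]
Then $\Omega\subset Z$, the set $\Omega$ is open in $\partial\fX_G$, and $Z$ is closed. The Mayer--Vietoris sequence for the closed cover of $Z$ by the $\ovl Y_{Q_j}$, restricted to $\Omega$, gives the first of the maps
\[
\cK[-1]\to C(\Omega)_z\to C(\partial\fX_G)_z\to C(Z)_z.
\]
Their composite is the isomorphism of Proposition~\ref{corner}(1), followed by the Mayer--Vietoris connecting map for $Z$. On $H^*(\ovl Y_Q)_z$, the kernel of the connecting map is the sum of the images of the $H^*(\ovl Y_{Q_j})_z$. By Proposition~\ref{isolated}, this kernel meets $H^*(\ovl Y_Q)_{z,\fn}$ trivially. So the map
\begin{equation}\label{inj}
\cK[-1]\to C(\partial\fX_G)_z
\end{equation}
is injective on cohomology after derived reduction to $E$. Represent it by a map of minimal models. This map is injective modulo the maximal ideal in each degree, so it is injective in each degree.

Let $A^\bullet$ and $B^\bullet$ be minimal models of $C(\fX_G^\circ)_z$ and $C(\fX_G)_z$. By (P3) and Proposition~\ref{vanishing}, we have $A^i=0$ for $i>D$ and $B^i=0$ for $i<D$. In particular $H^D(B^\bullet)\subset B^D$ is torsion-free. The natural map $A^\bullet\to B^\bullet$ has a single component, which is the composite
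\[
A^D\to H^D(A^\bullet)\to H^D(B^\bullet)\subset B^D.
\]
Suppose that it is zero. Then its cone $B^\bullet\oplus A^\bullet[1]$ is a minimal model of $C(\partial\fX_G)_z$. The summand $A^\bullet[1]$ lives in degrees at most $D-1$, and $B^\bullet$ lives in degrees at least $D$. So the differential from degree $D-1$ to degree $D$ is zero. Since \eqref{inj} is injective in each degree, the same holds for $\cK[-1]$. This contradicts Proposition~\ref{corner}(4).
\end{proof}

\section{Construction of Selmer classes}

We keep Setup~\ref{setup2}.

\subsection{The Galois representation of the family}

\begin{prop}\label{big}
There are a normal domain $\I$, finite and torsion-free over $\Lambda$, and a semisimple representation $\mathbf r\colon\Gal_{F,S}\to\GL_h(\Frac\I)$ with the following properties.
\begin{enumerate}
\item The trace of $\mathbf r$ is continuous with values in $\I$, and the irreducible summands of $\mathbf r$ are absolutely irreducible.
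\item For $v\mid p$, the restriction $\mathbf r|_{\Gal_v}$ has a flag with continuous characters $\boldsymbol\xi_{v,1},\dots,\boldsymbol\xi_{v,h}\colon\Gal_v\to\I^\times$.
\item There is a specialization $z\colon\I\to\cO$ that takes $\tr\mathbf r$ to the trace of the type of $z$, and takes the $\boldsymbol\xi_{v,i}$ to \eqref{seq}.
\item There is a specialization $y\colon\I\to\ovl\Q_p$ that takes these data to the type and parameter of a point as in Proposition~\ref{points}.
\end{enumerate}
\end{prop}
\begin{proof}
Let $J$ be the image of $H^D(C(\fX_G^\circ))\to H^D(C(\fX_G))$. Let $\T$ be the $\Lambda$-algebra generated by $\T_G$ and $T_p$ in the endomorphisms of $J\otimes\Frac\Lambda$. It is finite and torsion-free over $\Lambda$. By Theorem~\ref{family}, the point $z$ factors through $\T$. Let $\I_0$ be the quotient of $\T$ by a minimal prime contained in the kernel of $z$.

Outside a proper closed subset of $\Spec\Lambda[1/p]$, the specializations of $J$ are the ordinary interior cohomology groups in degree $D$. Regular dominant weights are Zariski dense. So the points $y$ of Proposition~\ref{points} are Zariski dense in $\Spec\I_0$.

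The compact ring $\I_0$ embeds as a closed subring of $\prod_y\ovl\Q_p$. This subring contains the value of $(\tr\varrho_y)_y$ on a dense set of Frobenius elements. So these traces define a continuous pseudocharacter with values in $\I_0$. It is the trace of a semisimple representation $\mathbf r$ over a finite extension of $\Frac\I_0$. We take this extension large enough for (1), let $\I$ be the normalization of $\I_0$ in it, and extend the specializations to $\I$. The action of $T_p$ defines the characters $\boldsymbol\xi_{v,i}$. This gives (1), (3) and (4).

For $g\in\Gal_F$ and $g_1,\dots,g_h\in\Gal_v$, we have
\[
\tr\mathbf r(g_1)=\sum_i\boldsymbol\xi_{v,i}(g_1),\qquad
\tr\Bigl(\mathbf r(g)\bigl(\mathbf r(g_1)-\boldsymbol\xi_{v,1}(g_1)\bigr)\cdots\bigl(\mathbf r(g_h)-\boldsymbol\xi_{v,h}(g_h)\bigr)\Bigr)=0,
\]
because these identities hold at every $y$. The trace form on the span of $\mathbf r(\Gal_F)$ is nondegenerate. So the product of the $h$ differences is zero.

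Let $\mathcal F_h$ be the whole space, and let $\mathcal F_{i-1}$ be the span of the $(\mathbf r(g)-\boldsymbol\xi_{v,i}(g))\mathcal F_i$ for $g\in\Gal_v$. Then $\mathcal F_0=0$, and $\Gal_v$ acts on $\mathcal F_i/\mathcal F_{i-1}$ by $\boldsymbol\xi_{v,i}$. These characters are distinct by (P2), so the first identity shows that each quotient is a line. This proves (2).
\end{proof}

Choose a discrete valuation ring $\mathcal R$ with fraction field $\Frac\I$ that dominates the localization of $\I$ at $\ker z$. Its residue field $E'$ is an extension of $E$.

Let $\mathcal B$ be the image of $\I[\Gal_F]$ under $\mathbf r$. The trace form embeds $\mathcal B$ in a finite free $\I$-module. So $\mathcal B$ is finite over $\I$, and the map $\Gal_F\to\mathcal B$ is continuous. In particular, $\mathbf r$ has stable $\mathcal R$-lattices. The composition factors of their reductions are the early and late constituents, extended to $E'$. These are absolutely irreducible, and they are pairwise nonisomorphic by (P2).

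\begin{lm}\label{mixed}
Some irreducible summand of $\mathbf r$ has both an early and a late constituent in its reduction.
\end{lm}
\begin{proof}
Otherwise $\mathbf r$ has a summand $\mathbf l$ of dimension $N$ whose reduction consists of the late constituents. Its determinant is a continuous character with values in $\I^\times$. By (P2), its restriction to $\Gal_v$ is the product of the $\boldsymbol\xi_{v,i}$ in the positions of the $\mathsf l_{v,i}$. Let $\chi$ be its specialization at a point $y$ as in Proposition~\ref{big}(4). Then $\chi$ is de Rham. Each Frobenius value of $\chi$ is a product of $N$ eigenvalues of $\varrho_y$. So $\chi$ has weight $N(h-1)$, and
\[
\sum_\tau\HT_\tau(\chi)=\tfrac12[F:\Q]N(h-1).
\]
On the other hand, add up the Hodge--Tate weights of $\varrho_y$ in the positions of all the $\mathsf e_{v,i}$ and $\mathsf l_{v,i}$, over all $\tau$. By the symmetry of the parameter, the total is $[F:\Q]N(h-1)$. Each $\mathsf l_{v,i}$ comes after $\mathsf e_{v,i}$, and the weights of $\varrho_y$ increase strictly. So $\sum_\tau\HT_\tau(\chi)$ is more than half of this total, a contradiction.
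\end{proof}

\subsection{Lattices}

The lattice argument below is a form of Ribet's lemma \cite{Rib}, due in higher dimension to Bella\"iche \cite{Bel}.

\begin{prop}\label{lattice}
There are a late constituent $A$ and an early constituent $B$ with $\Sel_S(\Hom(B,A))\ne0$.
\end{prop}
\begin{proof}
Take a summand as in Lemma~\ref{mixed}, a stable $\mathcal R$-lattice $\mathcal L$ in it, and an early constituent $B_0$ of the reduction. Consider the stable sublattices whose image in the reduction of $\mathcal L$ has $B_0$ as a constituent. By absolute irreducibility, they all contain a fixed sublattice of finite colength. So there is a minimal one, $\mathcal L_0$. By minimality, $B_0$ is the only simple quotient of the reduction of $\mathcal L_0$.

Among the quotients of this reduction that have a late constituent, choose one of least length and call it $\mathcal M$. Its socle is a single late constituent $A$. All its other constituents are early, and there is at least one, since $\mathcal M$ surjects onto $B_0$. Let $B$ be a simple submodule of $\mathcal M/A$. Its preimage in $\mathcal M$ is a nonsplit extension
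\[
0\to A\to\mathcal E\to B\to0
\]
of representations of $\Gal_{F,S}$ over $E'$.

For $v\mid p$, the flag of Proposition~\ref{big}(2) induces a flag on the subquotient $\mathcal E$. Its characters are those of $A$ and $B$, in the order of \eqref{seq}. As they are distinct, it induces the given flags on $A$ and $B$. Choose a linear splitting of $\mathcal E$ compatible with these flags. The resulting cocycle on $\Gal_v$ takes values in $\Hom(B,A)_v^+\otimes_EE'$. So the class of $\mathcal E$ satisfies the local condition at $v$.

Finally, the action on $\mathcal E$ factors through the finite-dimensional $E$-algebra $\mathcal B\otimes_{\I,z}E$. So a cocycle for $\mathcal E$ is a finite $E'$-linear combination of continuous cocycles with values in $\Hom(B,A)$. The class of $\mathcal E$ is therefore a nonzero element of $\Sel_S(\Hom(B,A))\otimes_EE'$.
\end{proof}

\subsection{Proofs of the main results}

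\begin{proof}[Proof of Theorem~\ref{A}]
The changes made in Setup~\ref{setup} and Proposition~\ref{general} affect neither $V$ nor its $L$-function. So we may work in Setup~\ref{setup2}. Proposition~\ref{lattice} gives a nonzero Selmer group in some row of \eqref{table}. By (P4), it is $\Sel_S(V)$ or $\Sel_S(V^c)$, with the standard condition. Conjugation by $c$ identifies these two groups. Lemma~\ref{bk} now gives $H^1_f(F,V)\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
Reorder the forms so that $k_1\ne k_2$, and exclude the primes dividing the levels. By \cite{Ram}, the representation $\rho_1=\rho_{f_1}\otimes\rho_{f_2}$ is attached to a cuspidal representation $\Pi_1$ of $\GL_4(\A_\Q)$. It is essentially self-dual. It is regular algebraic because $k_1\ne k_2$. It is $\iota$-ordinary because the valuations of its normalized Satake parameters at $p$ are its Hodge--Tate weights.

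The forms are non-CM, and $f_1$ and $f_2$ have different weights. By Goursat's lemma, the Zariski closure of the image of $\rho_{f_1}\oplus\rho_{f_2}$ contains $\mathrm{SL}_2\times\mathrm{SL}_2$. This remains true over the abelian extension $\Q(\mu_{p^\infty})$, so $\rho_1$ is irreducible there. The same holds for $\rho_2=\rho_{f_3}(m)^\vee$. This gives (H1).

The condition on the weights is (H2), and (H3) holds for all but finitely many $p$. So Theorem~\ref{A} applies.
\end{proof}

\end{document}
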